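\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VNP}{\mathsf{VNP}}
\newcommand{\Tree}{\mathsf{Tree}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\hgt}{\operatorname{ht}}

\title{The optimal tradeoff between width and length\\ of branching programs for $\VP$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors in the exponents, how many matrices of a given dimension must be multiplied to simulate an arithmetic circuit. Over every field and for every $1\le r\le\sqrt{\log d}$, a polynomial of degree $d$ with a circuit of size $s$ has an algebraic branching program of width $(sd)^{O(r)}$ and length $(sd)^{O((\log d)/r)}$. We prove a matching lower bound. There is an explicit family in $\VP$, of degree $d=(\log s)^{\Theta(1)}$, for which width $s^{r}$ forces length $s^{\Omega((\log d)/r)}$, for all $r$ from $1$ to a small multiple of $\sqrt{\log d}$. The programs need not be homogeneous, multilinear or ordered.

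The lower bound uses OpenAI's Euclidean prices for tensors. The main new step is to charge for the length of a program one address bit at a time, and to place the variables so that every bit position is cheap.
\end{abstract}

\section{Introduction}

An \emph{algebraic branching program} of \emph{width} $w$ and \emph{length} $\ell$ is a list of $\ell$ matrices of dimension $w\times w$ whose entries are affine forms. It computes a specified entry of their product. Programs of constant width are polynomially equivalent to formulas~\cite{BC92}, and programs measured by their size $w\ell$ are polynomially equivalent to determinants~\cite{MP08}. This paper asks how long such a program must be, for each width, to simulate a general circuit.

\subsection*{Depth reductions}

Hyafil~\cite{Hya79} and Valiant, Skyum, Berkowitz and Rackoff~\cite{VSBR83} showed that a circuit of size $s$ for a polynomial of degree $d$ can be turned into a formula of size $(sd)^{O(\log d)}$. By the theorem of Ben-Or and Cleve~\cite{BC92}, this gives a program of width $3$ and length $(sd)^{O(\log d)}$. The same balancing underlies the reductions to depth four~\cite{AV08,Koi12,Tav15}. Kumar and Saptharishi~\cite{KS15} motivate their lower bound for homogeneous depth-$5$ circuits by these reductions, and they ask whether a somewhat richer target model allows a cheaper reduction. We study that question for the reduction to formulas, where the extra resource is width.

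\subsection*{Lower bounds for circuits and branching programs}

Superpolynomial lower bounds are now known at every constant depth~\cite{LST21,For24}. In November 2026, Anthropic and OpenAI proved them for general circuits, separating $\VP$ from $\VNP$; see~\cite{Raz26} for an account. OpenAI's method assigns a price to a tensor whose indices are placed in Euclidean space~\cite{OAIa}. Applied to the polynomials of paths, trees and grids, it gives superpolynomial lower bounds for formulas, branching programs and circuits~\cite{OAIb}.

\paragraph{Why size lower bounds do not settle the question.}
One might try to bound the length by bounding the size. Theorem~\ref{thm:upper} below shows that, for a polynomial in $\VP$, this cannot give more than $(sd)^{O(\sqrt{\log d})}$. The true answer at polynomial width is $s^{\Theta(\log d)}$. Formula lower bounds do not help either, since converting a program of polynomial width to a formula already costs $s^{O(\log d)}$. The two resources have to be charged separately.

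\subsection*{Our contribution}

\begin{definition}[Tree polynomials]
Let $(V,E)$ be the complete ternary tree of height $h$, with $d=(3^{h+1}-1)/2$ vertices. Let $E(v)$ be the set of edges at $v$. Take a variable $x_{v,a}$ for each $v\in V$ and $a\in[n]^{E(v)}$, and put
\[
\Tree_{h,n}=\sum_{a\in[n]^E}\ \prod_{v\in V}x_{v,\,a|_{E(v)}}.
\]
\end{definition}

This polynomial has degree $d$. Summing from the leaves upward computes it with a circuit of size $O(dn^4)$. Our main theorem is the following.

\begin{theorem}\label{thm:lower}
Let $\F$ be any field, and let $r\ge1$, $h\ge5r^2$ and $n\ge2^{d^5}$ be integers. Every branching program of width at most $n^r$ that computes $\Tree_{h,n}$ over $\F$ has length at least $n^{h/(1000r)}$.
\end{theorem}

Every circuit can be simulated at this cost.

\begin{theorem}\label{thm:upper}
Let $\F$ be any field, and let $f$ be a polynomial of degree $d\ge2$ with a circuit of size $s$. For every integer $1\le r\le\sqrt{\log d}$, there is a branching program for $f$ of width $(sd)^{O(r)}$ and length $(sd)^{O((\log d)/r)}$. The implied constants are absolute.
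\end{theorem}

So, for small degree and for widths from $s$ up to $s^{c\sqrt{\log d}}$ with $c>0$ a small constant, the worst-case length obeys
\[
\log(\text{width})\cdot\log(\text{length})=\Theta(\log^2s\cdot\log d).
\]
The two ends of this curve are statements about formula size and program size (Section~\ref{sec:ends}), and we claim no priority for them. The contribution is the curve between them. As far as we know, neither bound was known there.

We do not obtain exponential lower bounds for general circuits, which remain the main goal of the programme described in~\cite{KS15}. Also, Theorem~\ref{thm:lower} needs polylogarithmic degree, while Theorem~\ref{thm:upper} holds in every degree.

\section{An overview of the proof}

The lower bound has three steps.
\begin{enumerate}
\item Place the indices of the coefficient tensor of a polynomial in Euclidean space, and use its price as the complexity measure.
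\item Show that every narrow, short program has price below $2|E|\log n$.
\item Observe that $\Tree_{h,n}$ has price exactly $2|E|\log n$.
\end{enumerate}

\paragraph{The complexity measure.}
Each edge gets its own coordinate axis, and its two ends are placed at opposite unit vectors. Any tensor can be built by sending all its indices to the origin, at price $2|E|\log n$. If a set of vertices has $\beta$ outgoing edges, moving the point where their indices are collected saves about $\sqrt\beta\log n$ per unit distance. This placement and this saving come from~\cite{OAIb}.

\paragraph{Paying for width and for length.}
We give each vertex its own collection point. The state of the program passes from point to point and costs $\log w$ per unit distance. At width $n^r$, a displacement across $4r^2$ edges therefore makes a profit. Each point must also know the \emph{address} of the matrix in which its vertex is read. An address has $\log\ell$ bits, and vertices that are read close together share their leading bits. A shared bit costs the Gaussian mean width of the points that share it.

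\paragraph{Making the bits cheap.}
Whatever the reading order, we find profitable cuts at about $h/r^2$ nested scales. We arrange them in a binary tree, with orthogonal displacements that halve in length at each scale. Every scale then earns the same profit, while the cost of each bit position is bounded by a convergent series. The profit is $\Omega((h/r)\log n)$ and the cost is $O(\log\ell)$.

\paragraph{The matching construction.}
A product gate is joined to each child by a summation index with polynomially many values. We replace this sum by a much shorter sum of matrix products, some of which evaluate the child before the parent and some after. Signed sums over different orders of contraction are the idea behind the recent refutation of the Exponential Time Hypothesis~\cite{Cla26}; see also~\cite{OAIeth}. Three matrix registers, used in rotation in the manner of~\cite{BC92}, keep the width from growing.

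\section{Notation}

Logarithms are to base $2$. In the lower bound we use the following conventions.
\begin{itemize}
\item We write $b=\log n$.
\item A \emph{subtree} consists of a vertex and all its descendants.
\item A \emph{half-edge} is a pair $(v,e)$ with $e\in E(v)$. For $e=\{u,v\}$, the points $y_{u,e}$ and $y_{v,e}$ are the two unit vectors on the $e$-th axis of $\R^E$.
\item For a polynomial $f$, the tensor $T(f)$ has one index $a_{v,e}\in[n]$ for each half-edge, placed at $y_{v,e}$. Its entry is the coefficient in $f$ of $\prod_vx_{v,a_v}$, where $a_v=(a_{v,e})_{e\in E(v)}$.
\item A \emph{shared label} with $q$ values is a tensor $\sum_{a=1}^qe_a\otimes\dots\otimes e_a$. One with two indices is a \emph{wire} of dimension $q$.
\end{itemize}

\subsection*{The complexity measure}

For a finite nonempty set $S$ in Euclidean space, let
\[
\delta(S)=\sqrt{2\pi}\;\mathbb E\max_{u\in S}\langle g,u\rangle,
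\]
where $g$ is a standard Gaussian vector. Then $\delta(\{u,v\})=\|u-v\|$, and $\delta(\eta S)=\eta\,\delta(S)$ for $\eta\ge0$. For maps $p,p'$ on a finite set $K$, and for a set $S$ of vectors of norm at most $\rho$, we have
\begin{equation}\label{eq:width}
\delta\bigl((p+p')(K)\bigr)\le\delta(p(K))+\delta(p'(K)),\qquad
\delta(S)\le3\rho\sqrt{\log|S|}.
\end{equation}
The second inequality follows from the standard bound $\rho\sqrt{2\ln|S|}$ on the expected maximum.

The next theorem is the only deep result used in the lower bound. We use it as stated by Raz~\cite[Definition~4.6 and Theorem~2]{Raz26}.

\begin{theorem}[OpenAI~\cite{OAIa,OAIb}]\label{thm:price}
Fix a field and a finite-dimensional Euclidean space. There is a function $H$, with values in $\R_{\ge0}\cup\{-\infty\}$, on tensors whose indices are placed at points of the space, with the following properties.
\begin{enumerate}
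\item $H(T\otimes U)=H(T)+H(U)$.
\item Applying at each point a linear map to the joint space of the indices placed there does not increase $H$. Indices of dimension one do not affect $H$.
\item A shared label with $q$ values whose indices occupy the set $S$ has price $\delta(S)\log q$.
\item If $T_1,\dots,T_N$ have the same format and placement, occupying the set $S$, then
$H(\sum_jT_j)\le\max_jH(T_j)+\delta(S)\log N$.
\end{enumerate}
\end{theorem}

In~\cite{Raz26}, part~3 is stated for distinct points. Repeated points make no difference by part~2, since copies of a label at one point can be merged or duplicated there. Our measure is $H(T(f))$.

\section{Complexity measure on a narrow branching program}\label{sec:measure}

Let $f$ be computed by $w\times w$ matrices $M_0,\dots,M_{2^m-1}$, where $m\ge1$. We identify their subscripts with $m$-bit strings, most significant bit first.

\subsection*{Schedules and their types}

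Write $M_t=M_t^0+\sum_vM_t^v$, where $M_t^0$ is constant and $M_t^v$ is linear in the variables $x_{v,a}$. A \emph{schedule} is an injection $\theta\colon V\to\{0,\dots,2^m-1\}$. Let $f_\theta$ be the output of the program when each $M_{\theta(v)}$ is replaced by $M_{\theta(v)}^v$ and every other $M_t$ by $M_t^0$. Expanding the product gives $T(f)=\sum_\theta T(f_\theta)$.

\begin{definition}[Types, gaps and classes]
The \emph{type} of $\theta$ consists of the ordering $v_1,\dots,v_d$ with $\theta(v_1)<\dots<\theta(v_d)$, together with the numbers $\lambda_1,\dots,\lambda_{d-1}$. Here $\lambda_k\in\{0,\dots,m-1\}$ is the length of the longest common prefix of $\theta(v_k)$ and $\theta(v_{k+1})$.

\emph{Gap} $k$ lies between $v_k$ and $v_{k+1}$, and its \emph{level} is $\lambda_k$. It is a \emph{gap of} $R\subseteq V$ if $R$ has vertices on both sides of it. An edge \emph{crosses} it if its ends are on different sides. For $i\in[m]$, the \emph{$i$-classes} are the runs of vertices obtained by cutting the ordering at every gap of level less than $i$.
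\end{definition}

Two vertices lie in the same $i$-class exactly when their addresses agree in the first $i$ bits. There are at most $(dm)^d$ types. Let $T_\sigma$ be the sum of $T(f_\theta)$ over the schedules of type $\sigma$, so that $T(f)=\sum_\sigma T_\sigma$. Fix a type $\sigma$.

\begin{lemma}[Price of one type]\label{lem:type}
For every map $P\colon V\to\R^E$ whose values have norm less than $1$,
\[
H(T_\sigma)\le b\sum_{(v,e)}\|y_{v,e}-P(v)\|
+\log w\sum_{k=1}^{d-1}\|P(v_k)-P(v_{k+1})\|
+\sum_{i=1}^m\ \sum_{i\text{-classes }K}\delta(P(K)).
\]
\end{lemma}

\begin{proof}
Assign a bit to each pair $(i,K)$ with $K$ an $i$-class. Let $\theta(v)$ be the string whose $i$-th bit is the one assigned to the $i$-class of $v$. Then $\theta(v_k)$ and $\theta(v_{k+1})$ agree in their first $\lambda_k$ bits. So $\theta$ is a schedule of type $\sigma$ exactly when, for every $k<d$, bit $\lambda_k+1$ is $0$ in $\theta(v_k)$ and $1$ in $\theta(v_{k+1})$. Every schedule of type $\sigma$ arises from exactly one assignment.

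For $k\in[d]$ and an address $t$, define a matrix $N_k(t)$ as follows. It is zero if $k>1$ and bit $\lambda_{k-1}+1$ of $t$ is $0$, or if $k<d$ and bit $\lambda_k+1$ of $t$ is $1$. Otherwise
\[
N_k(t)=M^0_{t^-}\cdots M^0_{t-1}\cdot M_t^{v_k}\cdot M^0_{t+1}\cdots M^0_{t^+}.
\]
Here $t^-$ is $t$ with all bits after position $\lambda_{k-1}+1$ set to $0$, and $t^+$ is $t$ with all bits after position $\lambda_k+1$ set to $1$. For $k=1$ we take $t^-=0$, and for $k=d$ we take $t^+=2^m-1$. In a schedule of type $\sigma$, the intervals $[t^-,t^+]$ of $v_1,\dots,v_d$ partition the addresses in order. Hence $T_\sigma$ is the tensor of the specified entry of
\begin{equation}\label{eq:chain}
\sum_{\text{bit assignments}}N_1(\theta(v_1))\cdots N_d(\theta(v_d)).
\end{equation}

Now take the tensor product of
\begin{itemize}
\item a wire of dimension $n$ from $y_{v,e}$ to $P(v)$, for each half-edge;
\item a wire of dimension $w$ from $P(v_k)$ to $P(v_{k+1})$, for each $k<d$;
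\item a shared label with two values and an index at $P(v)$ for every $v\in K$, for each pair $(i,K)$.
\end{itemize}
By parts 1 and 3 of Theorem~\ref{thm:price}, its price is the claimed bound. The indices belonging to $v_k$ at $P(v_k)$ specify a tuple $a\in[n]^{E(v_k)}$, a row, a column and an address $t$. (The output entry specifies the row when $k=1$ and the column when $k=d$.) Apply the linear functional that returns the coefficient of $x_{v_k,a}$ in that entry of $N_k(t)$. By~\eqref{eq:chain}, doing so for all $k$ leaves $T_\sigma$. Part~2 of Theorem~\ref{thm:price} finishes the proof.
\end{proof}

\subsection*{Many edges cross every gap of some subtree}

The following is the usual argument for the pathwidth of ternary trees.

\begin{lemma}\label{lem:cross}
Let $R$ be a subtree of height at least $\beta$. There is a subtree $R'\subseteq R$, of height smaller by exactly $\beta$, such that every gap of $R'$ is crossed by at least $\beta$ edges with both ends in $R\setminus R'$.
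\end{lemma}

\begin{proof}
Put $R_0=R$. Among the three subtrees rooted at the children of the root of $R_{j-1}$, choose one, $R_j$, that contains neither the first nor the last vertex of $R_{j-1}$ in the ordering. Let $R'=R_\beta$. The set $R_{j-1}\setminus R_j$ is connected and contains those two vertices. So every gap of $R_{j-1}$, and in particular every gap of $R'$, is crossed by an edge inside it. These $\beta$ sets are disjoint.
\end{proof}

\subsection*{Choosing the points}

\begin{lemma}[Main lemma]\label{lem:points}
Let $\beta,L\ge1$ be integers with $(\beta+1)L\le h$. For every type there is a map $p\colon V\to\R^E$ such that
\begin{enumerate}
\item[(a)] $\|p(v)\|^2\le2$ for every $v$;
\item[(b)] $\sum_{(v,e)}\langle y_{v,e},p(v)\rangle=L\sqrt\beta$;
\item[(c)] $\sum_{k=1}^{d-1}\|p(v_k)-p(v_{k+1})\|\le L$;
\item[(d)] $\sum_{i\text{-classes }K}\delta(p(K))\le36$ for every $i\in[m]$.
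\end{enumerate}
\end{lemma}

\begin{proof}
For each binary string $\nu$ of length less than $L$ we define a subtree $R_\nu$ of height $h-(\beta+1)|\nu|$. The empty string gets the whole tree. Given $R_\nu$, let $R'_\nu$ come from Lemma~\ref{lem:cross}. It has height at least $1$. Let $R_{\nu0}$ and $R_{\nu1}$ be the subtrees rooted at two different children of its root.

Let $\tau_\nu$ be a gap of $R'_\nu$ \emph{of least level}. Choose a set $F_\nu$ of $\beta$ edges inside $R_\nu\setminus R'_\nu$ that cross $\tau_\nu$. Writing $e^-$ for the earlier end of $e$, put
\[
z_\nu=\frac1{\sqrt\beta}\sum_{e\in F_\nu}y_{e^-,e}.
\]
The sets $R_\nu\setminus R'_\nu$ are pairwise disjoint, so the vectors $z_\nu$ are orthonormal. Define
\[
p_\nu(v)=\begin{cases}2^{-|\nu|}z_\nu&\text{if $v$ comes before $\tau_\nu$,}\\0&\text{otherwise,}\end{cases}
\qquad p=\sum_\nu p_\nu.
\]

Part (a) holds because $\sum_\nu4^{-|\nu|}\le2$. Each edge of $F_\nu$ has exactly one end before $\tau_\nu$, and $z_\nu$ is orthogonal to the axes of all other edges. So $p_\nu$ contributes $2^{-|\nu|}\sqrt\beta$ to the sum in (b). It has a single jump, of length $2^{-|\nu|}$. Since $\sum_\nu2^{-|\nu|}=L$, parts (b) and (c) follow.

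For (d), fix $i$ and call $\nu$ \emph{active} if $\tau_\nu$ has level at least $i$. If $\nu$ is not active, then $p_\nu$ is constant on every $i$-class. Suppose $\mu$ is active. Since $\tau_\mu$ has least level, every gap of $R'_\mu$ has level at least $i$, so $R'_\mu$ lies in a single $i$-class $K_\mu$. If $\nu$ has $\mu$ as a prefix, then $\tau_\nu$ is a gap of $R'_\mu$. Thus $\nu$ is active too, and $p_\nu$ is constant on every $i$-class other than $K_\mu$.

Let $\mathcal A$ be the set of active strings with no active proper prefix. For $\mu\in\mathcal A$ and $j\ge0$, let $p_{\mu,j}$ be the sum of $p_\nu$ over the strings $\nu$ that extend $\mu$ by $j$ bits. A single point has $\delta=0$, so~\eqref{eq:width} gives
\[
\sum_{i\text{-classes }K}\delta(p(K))\le\sum_{\mu\in\mathcal A}\sum_{j\ge0}\delta\bigl(p_{\mu,j}(K_\mu)\bigr).
\]
The map $p_{\mu,j}$ has at most $2^j$ jumps, so it takes at most $2^{j+1}$ values. By orthonormality, each value has norm at most $2^{-|\mu|-j}\cdot2^{j/2}$. Using~\eqref{eq:width} again, the last sum is at most
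\[
\sum_{\mu\in\mathcal A}2^{-|\mu|}\cdot3\sum_{j\ge0}2^{-j/2}\sqrt{j+1}.
\]
The inner sum is at most $\sum_j(j+1)2^{-j/2}=(1-2^{-1/2})^{-2}<12$. The set $\mathcal A$ is prefix-free, so $\sum_{\mu\in\mathcal A}2^{-|\mu|}\le1$ by Kraft's inequality. This proves (d).
\end{proof}

\subsection{Upper bound on the complexity measure}

\begin{lemma}\label{lem:program}
Let $r\ge1$ and $h\ge5r^2$ be integers, and let $b\ge300$. If $w\le n^r$ and $m\le bh/(1000r)+1$, then
\[
H(T(f))\le2|E|b-\frac b{32d}+d^2\log(dm).
\]
\end{lemma}

\begin{proof}
Take $\beta=4r^2$ and $L=\lfloor h/(\beta+1)\rfloor$. Then $L\ge1$ and $L\ge h/(10r^2)$. It follows that
\[
36m\le0.36\,bLr+36\le bLr/2.
\]
Fix a type $\sigma$, take $p$ from Lemma~\ref{lem:points}, and apply Lemma~\ref{lem:type} to $P=\eta p$ with $\eta=1/(8d)$. For a unit vector $y$, the inequality $\sqrt{1+x}\le1+x/2$ and part (a) give
\[
\|y-\eta p(v)\|\le1-\eta\langle y,p(v)\rangle+\eta^2.
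\]
There are $2|E|\le2d$ half-edges. Using (b), (c) and (d), we get
\begin{align*}
H(T_\sigma)&\le\bigl(2|E|b-2\eta bLr+2d\eta^2b\bigr)+\eta bLr+36\eta m\\
&\le2|E|b-\eta b/2+2d\eta^2b\\
&=2|E|b-\frac b{32d}.
\end{align*}
Since $h\ge5$, we have $d\ge364$. So the set of points $y_{v,e}$ has $\delta\le3\sqrt{\log(2d)}\le d$. Part~4 of Theorem~\ref{thm:price}, applied to the at most $(dm)^d$ types, gives the lemma.
\end{proof}

\section{Wrapping up the lower bound}

\begin{lemma}\label{lem:tree}
$H(T(\Tree_{h,n}))=2|E|b$.
\end{lemma}

\begin{proof}
An entry of this tensor is $1$ if the two indices of every edge agree, and $0$ otherwise. So the tensor is a product of $|E|$ wires, each of dimension $n$ and length $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose a program of width at most $n^r$ and length less than $n^{h/(1000r)}$ computes $\Tree_{h,n}$. Pad it with identity matrices to length $2^m$, where $1\le m\le bh/(1000r)+1\le bd$. Since $d\le b^{1/5}$, Lemmas~\ref{lem:program} and~\ref{lem:tree} give
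\[
b\le32d^3\log(d^2b)\le45\,b^{3/5}\log b.
\]
This is false for $b\ge2^{42}$, and $b\ge d^5\ge364^5>2^{42}$.
\end{proof}

\section{A matching depth reduction}

We start from the classical normal form.

\begin{theorem}[\cite{VSBR83}]\label{thm:vsbr}
Let $f$ have degree $d\ge2$ and a circuit of size $s$. There are $S=(sd)^{O(1)}$, $\Delta=O(\log d)$ and polynomials $f_{i,a}$, for $0\le i\le\Delta$ and $a\in[S]$, with the following properties. Each $f_{0,a}$ is affine. For $i\ge1$, each $f_{i,a}$ is a linear combination of products $f_{i-1,a'}f_{i-1,a''}$. Finally, $f=f_{\Delta,1}$.
\end{theorem}

This is their circuit of multiplicative depth $O(\log d)$, arranged in layers by including the constant $1$ in every layer.

The other ingredient is a rectangular anticommutation relation, proved in Appendix~\ref{app:relation}. It is of the same kind as the Hurwitz--Radon identities and Hrube\v s's subquadratic sum-of-squares formulas~\cite{Hru24}. The curvature theorem of~\cite{OAIa} suggested its parameters. We claim no priority for the relation itself.

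\begin{lemma}\label{lem:relation}
For all integers $t,r\ge1$ there are $1\le D\le2^{72tr}$, an integer $\kappa=O(t^2r^6)\cdot2^{7t/r}$, and $D\times D$ matrices $X_{a,k},X'_{a,k},Z_{a,k},Z'_{a,k}$ over $\F$, for $a\in[2^t]$ and $k\in[\kappa]$, such that
\[
\sum_{k=1}^\kappa\bigl(X_{a,k}X'_{a',k}+Z'_{a',k}Z_{a,k}\bigr)=
\begin{cases}I&\text{if }a=a',\\0&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take the normal form of Theorem~\ref{thm:vsbr}, padded with zero polynomials so that $S=2^t\ge d$, and take the matrices of Lemma~\ref{lem:relation}. Since $r\le\sqrt t$, we have $t^2r^6\le t^5=2^{O(t/r)}$. Hence $D=S^{O(r)}$ and $\kappa=S^{O(1/r)}$.

A \emph{layer-$i$ matrix} is a matrix $\sum_af_{i,a}Y_a$ with $Y_a\in\F^{D\times D}$. For a $D\times D$ matrix $U$, write
\[
U^{[1]}=U\otimes I\otimes I,\qquad U^{[2]}=I\otimes U\otimes I,\qquad U^{[3]}=I\otimes I\otimes U.
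\]

\begin{claim}\label{clm:step}
Let $U$ be a layer-$i$ matrix with $i\ge1$, and let $c\in[3]$. Then $U^{[c]}$ is a sum of $4\kappa^2$ products of three matrices. In each product one factor is constant, and each of the other two has the form $W^{[c']}$ with $W$ a layer-$(i-1)$ matrix.
\end{claim}

To prove the claim we may take $c=1$, by symmetry. Write $g_a=f_{i-1,a}$, so that $U=\sum_{a,a'}g_ag_{a'}Y_{a,a'}$ for some constant matrices $Y_{a,a'}$. Put $W_k=\sum_ag_aX'_{a,k}$ and $W'_k=\sum_ag_aZ'_{a,k}$. These are layer-$(i-1)$ matrices, and Lemma~\ref{lem:relation} gives
\[
g_aI=\sum_k\bigl(X_{a,k}W_k+W'_kZ_{a,k}\bigr).
\]
Substitute this twice into $U^{[1]}=\sum_{a,a'}Y_{a,a'}\otimes(g_aI)\otimes(g_{a'}I)$. Each pair $(k,k')$ gives four terms. The matrices $W_k$ and $W'_k$ do not depend on $a$ or $a'$, so in each term they factor out, on the right and on the left respectively. For example,
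\[
\sum_{a,a'}Y_{a,a'}\otimes X_{a,k}W_k\otimes W'_{k'}Z_{a',k'}
=(W'_{k'})^{[3]}\Bigl(\sum_{a,a'}Y_{a,a'}\otimes X_{a,k}\otimes Z_{a',k'}\Bigr)W_k^{[2]}.
\]
This proves the claim.

We finish with the argument of Ben-Or and Cleve~\cite{BC92}. For a $D^3\times D^3$ matrix $A$ and distinct $u,v\in[3]$, let $G_{uv}(A)$ be the $3\times3$ block identity matrix with $A$ added in block $(u,v)$. The \emph{cost} of $A$ is the least $\ell$ such that every $G_{uv}(\pm A)$ is a product of at most $\ell$ affine matrices of dimension $3D^3$. For distinct $u,v,z$,
\[
G_{uv}(A+B)=G_{uv}(A)G_{uv}(B),\qquad
G_{uv}(AB)=G_{uz}(A)G_{zv}(B)G_{uz}(-A)G_{zv}(-B).
\]
So cost is subadditive, and a product of three matrices of cost at most $\ell$ has cost at most $10\ell$. Affine matrices have cost at most $1$. By Claim~\ref{clm:step} and induction, $U^{[c]}$ has cost at most $(40\kappa^2)^i$ for every layer-$i$ matrix $U$. Applying this to $U=fI$ gives a program for $f$ of width $3D^3=S^{O(r)}$ and length $(40\kappa^2)^\Delta=S^{O(\Delta/r)}$.
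\end{proof}

\section{Discussion}

\subsection{The two ends of the curve}\label{sec:ends}

A formula of size $s$ has a program of width $3$ and length $s^{O(1)}$~\cite{BC92}. So the case $r=1$ of Theorem~\ref{thm:lower} shows that $\Tree_{h,n}$ needs formulas of size $n^{\Omega(\log d)}$, matching~\cite{Hya79,VSBR83}. At $r=\Theta(\sqrt{\log d})$ the width and the length balance, and the two theorems give worst-case program size $s^{\Theta(\sqrt{\log d})}$ in the same range of degrees.

\subsection{Is cancellation needed?}

Yes. Monotone programs for tree polynomials need size $n^{\Omega(h)}$~\cite{HY16,KPR22}, so Theorem~\ref{thm:upper} has no monotone analogue when $r$ grows.

\subsection{Lower bounds in higher degree?}

The hypothesis $\log n\ge d^5$ is needed to make the saving $b/(32d)$ outweigh the price of summing over types. The power $5$ is not optimized. However, the types include all $d!$ reading orders, so this argument does not reach polynomial degree. We do not know whether Theorem~\ref{thm:upper} is optimal when $d=s^{\Omega(1)}$.

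\appendix
\section{Proof of the anticommutation relation}\label{app:relation}

We prove Lemma~\ref{lem:relation}. Put $q=2t$ and $J=2\lceil r\log r\rceil+1$, so that $J$ is odd and $J\le3r^2$. Since $\binom{2t}t\ge2^t$, we may index the matrices by $t$-element subsets $A,B\subseteq[q]$.

Let $\Lambda$ be the exterior algebra over $\F$ on generators $\xi_{j,k}$, with \emph{row} $j\in\{0,\dots,J\}$ and \emph{column} $k\in[q]$. Identify its basis monomials with sets $\Theta$ of generators. The \emph{height} of $\Theta$ is $\hgt(\Theta)=\sum_{\xi_{j,k}\in\Theta}(j-J/2)$. Its \emph{even count} is its number of generators in even rows. Call $\Theta$ \emph{anchored} if it contains all of row $J$ and none of row $0$.

For numbers $h_0$ and $e_0$ to be chosen, let $\mathcal M$ be the span of the anchored monomials of height $h_0$ and even count $e_0$. Let $\mathcal N$ be the span of all monomials of height at least $h_0-t$.

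\subsubsection*{The identity}

Let $c_{j,k}$ be left multiplication by $\xi_{j,k}$, and let $\partial_{j,k}$ be contraction with the dual basis vector. The operators $c_{j,k}$ and $\partial_{j',k'}$ anticommute unless $(j,k)=(j',k')$, and $c_{j,k}\partial_{j,k}$ fixes every monomial containing $\xi_{j,k}$. Put
\[
P_k=\sum_{j\text{ even}}c_{j,k},\qquad Q_k=\sum_{j\text{ odd}}\partial_{j,k}.
\]
For $A=\{k_1<\dots<k_t\}$, let $P_A=P_{k_1}\cdots P_{k_t}$ and $Q_A=Q_{k_t}\cdots Q_{k_1}$.

Let $g$ be the automorphism of $\Lambda$ that fixes the odd rows and sends
\[
\xi_{j,k}\mapsto\xi_{j,k}+\xi_{j+1,k}-\xi_{j-1,k}\qquad(j\text{ even}),
\]
where $\xi_{-1,k}=0$. Its inverse has the two signs reversed. Conjugation by $g$ turns multiplication by $\xi$ into multiplication by $g\xi$, and contraction with $\varphi$ into contraction with $\varphi\circ g^{-1}$. Both sums telescope:
\[
gP_kg^{-1}=P_k+c_{J,k},\qquad gQ_kg^{-1}=Q_k-\partial_{0,k}.
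\]
Let $\iota\colon\mathcal M\to\Lambda$ be the inclusion and $\pi\colon\Lambda\to\mathcal M$ the coordinate projection. We claim that
\begin{equation}\label{eq:delta}
\pi\,g\,P_AQ_B\,g^{-1}\iota=\begin{cases}I&\text{if }A=B,\\0&\text{otherwise.}\end{cases}
\end{equation}
Expand the conjugated factors and apply them to a monomial of $\mathcal M$. Terms containing some $\partial_{0,k}$ vanish, because row $0$ is empty. Among the rest, terms containing some $P_k$ raise the even count and are killed by $\pi$. The remaining term applies $Q_B$, which deletes one generator from each column of $B$, and then multiplies by $\xi_{J,k}$ for all $k\in A$. Row $J$ was full, so the result vanishes unless $A=B$ and exactly those generators were deleted. In that case the monomial is restored with its sign. This proves~\eqref{eq:delta}.

Write $g=\sum_{i\ge0}g_i$ and $g^{-1}=\sum_{i\ge0}g'_i$, where the $i$-th parts lower the even count by $i$. They do so by moving $i$ generators to adjacent rows, so they change the height by at most $i$. As $P_AQ_B$ raises the even count by exactly $t$, parts with $i>t$ contribute nothing to~\eqref{eq:delta}. Its left side therefore equals $\Out\,P_AQ_B\,\In$, where
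\[
\In=\sum_{i\le t}g'_i\,\iota,\qquad\Out=\pi\sum_{i\le t}g_i.
\]
The image of $\In$ lies in $\mathcal N$, and $\Out$ kills every monomial outside $\mathcal N$.

Expand $Q_B$ into products of $t$ contractions. Each product changes the height by a fixed amount. Let $Q_B^-$ be the sum of those that lower it, and $Q_B^+$ the sum of the others. Then $Q_B^+\In$ has image in $\mathcal N$, and $\Out\,Q_B^-$ kills every monomial outside $\mathcal N$. Since $P_A$ and $Q_B^-$ involve different rows, $P_AQ_B^-=(-1)^tQ_B^-P_A$. Writing $\pi'$ for the coordinate projection onto $\mathcal N$, the left side of~\eqref{eq:delta} is
\begin{equation}\label{eq:split}
\underbrace{\bigl(\Out\,P_A|_{\mathcal N}\bigr)}_{X_A}\ \underbrace{\bigl(Q_B^+\In\bigr)}_{X'_B}
\;+\;
\underbrace{\bigl((-1)^t\Out\,Q_B^-|_{\mathcal N}\bigr)}_{Z'_B}\ \underbrace{\bigl(\pi'P_A\In\bigr)}_{Z_A}.
\end{equation}
Both products are maps $\mathcal M\to\mathcal N\to\mathcal M$.

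\subsubsection*{Choosing $h_0$ and $e_0$}

Choose $\Theta$ at random, with probability $\Pr[\Theta]$ proportional to $2^{\hgt(\Theta)/r}$. The generators are then included independently, those of row $j$ with odds $2^{(j-J/2)/r}$. With $x=2^{-J/(2r)}\le1/r$, the probability of being anchored is $(1+x)^{-2q}\ge e^{-2q/r}$.

A bit that is $1$ with probability $\alpha$ has entropy at most $2\sqrt{\alpha(1-\alpha)}$. So each generator of row $j$ contributes entropy at most $2\cdot2^{-|j-J/2|/(2r)}$. Summed over the rows, this is at most $4/(1-2^{-1/(2r)})\le16r$. Conditioning on being anchored affects only rows $0$ and $J$, so
\[
\mathbb E\bigl[-\log\Pr[\Theta]\ \big|\ \Theta\text{ anchored}\bigr]\le2q\log(1+x)+16qr\le18qr.
\]
By Markov's inequality, the anchored monomials with $\Pr[\Theta]\ge2^{-36qr}$ have total probability at least $e^{-2q/r}/2$.

The pair (height, even count) takes at most $15q^2J^3$ values, and $\Pr[\Theta]$ depends only on the height. So we can choose $h_0$ and $e_0$ such that the monomials of $\mathcal M$ have a common probability $\rho\ge2^{-36qr}$ and
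\[
1\ge\rho\dim\mathcal M\ge\frac{e^{-2q/r}}{30q^2J^3}.
\]
Thus $D=\dim\mathcal M$ satisfies $1\le D\le2^{72tr}$. Every monomial of $\mathcal N$ has probability at least $2^{-t/r}\rho$, so $\dim\mathcal N\le2^{t/r}/\rho$. Therefore
\[
\frac{\dim\mathcal N}{D}\le30q^2J^3e^{2q/r}2^{t/r}\le120\,t^2J^3\,2^{7t/r}.
\]
Let $\kappa=\lceil\dim\mathcal N/D\rceil$. Pad $\mathcal N$ with zero coordinates to dimension $\kappa D$, and cut each of the four maps in~\eqref{eq:split} into $\kappa$ square blocks. These blocks satisfy Lemma~\ref{lem:relation}.\qed

\end{document}
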